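\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[left=2.5cm,right=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\e{\mathbb E}
\def\p{\mathbb P}
\def\L{{\mathscr L}}
\def\T{{\mathcal T}}
\def\P{{\mathcal P}}
\def\N{{\mathcal N}}
\def\Var{\operatorname{Var}}
\def\cvp{\xrightarrow{\rm (p)}}
\def\cvd{\xrightarrow{\rm (d)}}

\title[Gaussian fluctuations of light paths and tours]{Gaussian fluctuations for average-weight percolation and the travelling salesman problem on the complete graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
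Give the edges of the complete graph on $n$ vertices independent exponential weights of mean $n$. The longest path of average weight at most $c$ covers a proportion of the vertices strictly between $0$ and $1$ when $c$ lies between $1/e$ and the travelling salesman constant $2.0415\ldots$ We prove that its length obeys a central limit theorem on the whole of this interval. We also prove a central limit theorem for the weight of the lightest path with $\delta n$ edges and of the lightest Hamilton cycle. In particular, the mean-field travelling salesman problem has Gaussian fluctuations. All the variances are given explicitly by the cavity equation. The proof shows that the Hoeffding decomposition of the optimal weight is asymptotically carried by trees.
\end{abstract}

\subjclass[2020]{60C05, 60F05, 90C27, 05C80}
\keywords{Average-weight percolation, travelling salesman problem, central limit theorem, cavity method.}

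\maketitle

\section{Introduction}

Let the edges of the complete graph $K_n$ carry independent exponential weights $w_e$ of mean $n$. Paths are self-avoiding throughout, and a \emph{tour} is a cycle through all the vertices. For a path or a tour $P$, we write $|P|$ for its number of edges and $w(P)$ for their total weight. For $1\le k\le n$ and $c>0$, set
\[
W_n(k):=\min\{w(P): |P|=k\},\qquad
\L(n,c):=\max\{|P|: P \text{ a path},\ w(P)\le c|P|\}.
\]
Thus $W_n(n)$ is the value of the mean-field travelling salesman problem (TSP), and $\L(n,c)$ is the length of the longest path of average weight at most $c$.

Aldous \cite{aldous98} showed that $\L(n,c)$ becomes linear in $n$ when $c$ crosses $1/e$. Ding \cite{ding} found a critical window of width $\ln^{-2}n$. Ding and Goswami \cite{ding_goswami} proved that there are constants $C_1,C_2>0$ such that, for all small $\varepsilon>0$,
\begin{equation}\label{DG}
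\p\Big(ne^{-C_1/\sqrt\varepsilon}\le \L\big(n,\tfrac1e+\varepsilon\big)\le ne^{-C_2/\sqrt\varepsilon}\Big)\to1,\qquad n\to\infty.
\end{equation}
A\"id\'ekon and Hu \cite{aidekon_hu} then identified the constant in the exponent of \eqref{DG}, and located the onset of polynomial length at $c=\frac1e(1+\frac{\pi^2}{2\ln^2n})$. At the other end of the supercritical phase, W\"astlund \cite{wastlund10}, using a comparison with $2$-factors due to Frieze \cite{frieze}, confirmed the prediction of M\'ezard, Parisi and Krauth \cite{mezard_parisi,krauth_mezard} that
\[
\tfrac1n W_n(n)\cvp \tau=2.0415\ldots
\]
For $c\in(1/e,\tau)$, Aldous \cite{aldous05} predicted the limit of $\L(n,c)/n$ by the cavity method.

All these statements concern the leading order. As far as we know, no limit law has been obtained for the fluctuations of $\L(n,c)$ in the supercritical phase, or for those of the TSP. This paper determines both.

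The answer involves a scalar form of Aldous's cavity equation. Let $\xi_1<\xi_2<\cdots$ be a Poisson process of rate $1$ on $(0,\infty)$. Let $X,X',X_1,X_2,\ldots$ be i.i.d.\ real variables, independent of $(\xi_i)$, with $\e[X^+]<\infty$. Write $\eta_1<\eta_2<\cdots$ for the increasing rearrangement of $(\xi_i-X_i)_{i\ge1}$. For $\lambda\in(1/e,\infty]$, the equation is
\begin{equation}\label{RDE}
X\overset{\rm (d)}{=}\min(\eta_2,\ \lambda-\eta_1).
\end{equation}
We shall see in Proposition \ref{p:first} that it has exactly one solution. Using this solution, define
\[
\delta(\lambda):=\p(\eta_1+\eta_2<\lambda),\qquad \omega(\lambda):=\tfrac14\,\e\big[(X+X')_+^2\big],
\]
\begin{equation}\label{def:sigma}
\sigma^2(\lambda):=\Var\big(\min(\lambda,\eta_1+\eta_2)\big)-\tfrac16\,\e\big[(X+X')_+^3\big].
\end{equation}
We shall also see that $\delta$ and $\omega/\delta$ are increasing bijections from $(1/e,\infty]$ onto $(0,1]$ and $(1/e,\tau]$ respectively, and that $\omega(\lambda)/\delta(\lambda)<\lambda$.

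\begin{theorem}\label{t:W}
Let $\lambda\in(1/e,\infty]$, and let $k_n\le n$ satisfy $k_n/n\to\delta(\lambda)$. Then $0<\sigma^2(\lambda)<\infty$, and as $n\to\infty$,
\[
\frac{\Var W_n(k_n)}{n}\to\sigma^2(\lambda),\qquad
\frac{W_n(k_n)-\e W_n(k_n)}{\sqrt n}\cvd \N\big(0,\sigma^2(\lambda)\big).
\]
\end{theorem}

The case $k_n=n$, $\lambda=\infty$, is the TSP. We restate it in the usual normalization. Let $G$ be the solution of the Krauth--M\'ezard equation
\begin{equation}\label{KM}
G'(x)=\big(1+G(-x)\big)e^{-G(-x)},\qquad \big(2+G(0)\big)e^{-G(0)}=1,\qquad G>0.
\end{equation}

\begin{corollary}\label{c:TSP}
Let $T_n$ be the weight of the lightest tour of $K_n$ when the weights are i.i.d.\ and either uniform on $[0,1]$ or exponential of mean $1$. Then
\[
n\Var T_n\to\sigma_*^2,\qquad \sqrt n\,(T_n-\e T_n)\cvd\N(0,\sigma_*^2),
\]
where
\[
\sigma_*^2=\Var(\eta_1+\eta_2)-\int_{-\infty}^\infty G(x)G(-x)\,dx
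\]
and $(\eta_1,\eta_2)$ has density $G'(x)G'(y)e^{-G(y)}$ on $\{x<y\}$.
\end{corollary}

A numerical quadrature, which plays no role in the proofs, gives $\sigma_*^2\approx3.73$.

\begin{theorem}\label{t:L}
Let $c\in(1/e,\tau)$, and let $\lambda$ be such that $\omega(\lambda)=c\,\delta(\lambda)$. There are deterministic integers $\ell_n\sim\delta(\lambda)n$ such that
\[
\frac{\L(n,c)-\ell_n}{\sqrt n}\cvd\N\Big(0,\frac{\sigma^2(\lambda)}{(\lambda-c)^2}\Big).
\]
\end{theorem}

Theorem \ref{t:L} contains the law of large numbers predicted in \cite{aldous05}, which we have to prove on the way. Two questions are left open. We do not show that $\e W_n(k_n)$ and $\ell_n$ agree with their first-order approximations up to $o(\sqrt n)$. Nor do we treat sequences $c_n\to1/e$.

\bigskip
Let us describe the proof. The usual approach to the TSP drops the connectivity constraint and restores it afterwards. The known bounds on the cost of this operation are much larger than $\sqrt n$, so they cannot transfer a central limit theorem. We therefore compare derivatives instead of values. The derivative of $W_n(k)$ with respect to $w_e$ is the indicator that $e$ lies on the optimal path. An error $o(n)$ in the values is enough to show that this indicator is close to a function of the weights near $e$. A Poincar\'e inequality then controls the fluctuations, provided heavy edges contribute little. We obtain this last property from a deterministic way of joining $m$ paths at a cost $O(m\ln^2(en/m))$.

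It follows that the Hoeffding decomposition of $W_n(k)$, whose terms are indexed by subgraphs $H$ of $K_n$, is asymptotically carried by bounded trees. This gives the Gaussian limit. It also gives the variance. Resampling the edges at each vertex in turn counts the term $H$ once per vertex of $H$, and resampling each edge in turn counts it once per edge. A tree has one more vertex than it has edges, so the variance is the difference of these two sums. They are the two terms of \eqref{def:sigma}. As a check, the same recipe applied formally to the assignment problem gives $4\zeta(2)-4\zeta(3)$, the variance found by W\"astlund \cite{wastlund05}.

\bigskip
Central limit theorems are known for some other optimization problems with random weights. Janson \cite{janson} treated the minimal spanning tree. Cao \cite{cao} and Jing, Lam and Sen \cite{JLS} treated matching problems on sparse random graphs, through the locality of the optimum. Mordant \cite{mordant} recently treated the assignment problem by means of its dual potentials. For matchings, variances were computed with replicas in \cite{MPS}. Our analysis of the limiting tree follows the objective method of Aldous \cite{aldous01,aldous_steele}. Related uniqueness arguments appear in \cite{ELMP} for matchings, and the case $\lambda=\infty$ of \eqref{RDE} is studied in \cite{khandwawala}. Hoeffding decompositions indexed by graphs go back to Janson and Nowicki \cite{janson_nowicki}.

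\bigskip
Section \ref{s:W} proves Theorem \ref{t:W} and Corollary \ref{c:TSP}, and Section \ref{s:L} proves Theorem \ref{t:L}. Both rely on three results on the structure of optimal paths, which are stated in Section \ref{s:W} and proved in Section \ref{s:aux}.

\section{Proofs of Theorem \ref{t:W} and Corollary \ref{c:TSP}}\label{s:W}

The letter $C$ denotes constants whose value may change from line to line. We write $o_{R,n}(1)$ for a quantity which tends to $0$ when $n\to\infty$ and then $R\to\infty$.

\subsection{Structure of optimal paths}

A \emph{family} is a collection of vertex-disjoint paths of $K_n$, where a single vertex counts as a path.

\begin{lemma}\label{l:join}
For every $B\ge0$ there is a constant $C$ such that the following holds with probability $1-O(n^{-20})$, simultaneously for all $m\ge1$ and all families of $m$ paths with total weight at most $Bn$. If the family covers $s$ vertices, then there is a path covering at least $s$ vertices, and a tour if $s=n$, whose weight exceeds that of the family by at most $Cm\ln^2(en/m)$.
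\end{lemma}

The proof is given in Section \ref{sub:join}. Applied to the family of all single vertices, the lemma gives $W_n(n)\le Cn$. We may therefore apply it again to pieces of optimal paths. Adding single vertices to an optimal path shows that, with probability $1-O(n^{-20})$,
\begin{equation}\label{equicont}
0\le W_n(k+m)-W_n(k)\le Cm\ln^2(en/m)\qquad\text{whenever } k+m\le n.
\end{equation}
Now remove the $m$ heaviest edges of an optimal path or tour, join the pieces, and discard the surplus edges. By optimality, the $m$-th heaviest edge has weight at most $C\ln^2(en/m)$. Since $\e[\max_e w_e^8]=O(n^9)$, the exceptional event is negligible, and
\begin{equation}\label{fourth}
\e\Big[\max_{P:\,w(P)=W_n(|P|)}\ \sum_{e\in P}w_e^4\Big]\le Cn .
\end{equation}

The Poisson weighted infinite tree $\T$ has a root $o$, and each of its vertices is joined to its children by edges whose weights form an independent copy of $(\xi_i)$. It is the local weak limit of $K_n$, and the neighbourhoods of distinct fixed vertices of $K_n$ are asymptotically independent \cite{aldous_steele}. We write $\T_i$ for the subtree of the $i$-th child of $o$.

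\begin{proposition}\label{p:first}
{\rm (i)} For $\lambda\in(1/e,\infty]$, equation \eqref{RDE} has a unique solution. It has finite moments of all orders and is unbounded above. It can be realized as a measurable function $X=X(\T)$ such that \eqref{RDE} holds almost surely with $X_i=X(\T_i)$.

{\rm (ii)} The map $\delta$ is an increasing homeomorphism from $(1/e,\infty]$ onto $(0,1]$. Define $\Omega(0):=0$ and $\Omega(\delta(\lambda)):=\omega(\lambda)$. Then $\Omega$ is continuous on $[0,1]$, $\Omega'(\delta(\lambda))=\lambda$ for finite $\lambda$, and
\[
\max_{1\le k\le n}\Big|\frac{W_n(k)}{n}-\Omega\Big(\frac kn\Big)\Big|\cvp0 .
\]
\end{proposition}

In particular $\Omega(1)=\tau$. Moreover $\Omega(s)/s$ is the mean of $\Omega'$ over $(0,s)$, which gives the properties of $\omega/\delta$ announced in the introduction.

Fix $\lambda$. The \emph{$R$-ball} of a rooted weighted graph is the union of the paths from the root which have at most $R$ edges, all of weight at most $R$. Choose continuous functions $X^R$ of the $R$-ball of $\T$ such that $|X^R|\le R/2$ and $X^R\to X$ in $L^8$ as $R\to\infty$. Set $X^R=0$ on balls which are not trees. For distinct vertices $u,v$ of $K_n$, let $X^R(u\to v)$ be the value of $X^R$ on the graph $K_n$ with $v$ deleted, rooted at $u$. For an edge $e=uv$, set
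\[
\theta^R_e:=X^R(u\to v)+X^R(v\to u),\qquad \Phi_e:=-(\theta^R_e-w_e)^+,
\]
and let $F^R:=\{e: w_e<\theta^R_e\}$. For a vertex $v$, consider the two smallest of the numbers $w_{uv}-X^R(u\to v)$, $u\ne v$. Let $\Psi_v$ be the minimum of their sum and $\lambda$. Let $S^R_v$ consist of the two corresponding edges if their sum is less than $\lambda$, and be empty otherwise. Then, almost everywhere,
\begin{equation}\label{deriv}
\frac{\partial\Phi_e}{\partial w_e}={\bf 1}_{\{e\in F^R\}},\qquad
\frac{\partial\Psi_v}{\partial w_e}={\bf 1}_{\{e\in S^R_v\}}\quad\text{for } e\ni v .
\end{equation}
The same definitions make sense on $\T$. There we write $\eta^R_1<\eta^R_2<\cdots$ for the ordered values of $\xi_i-X^R(\T_i)$. The variable $Y^R:=\sup_i(|X^R(\T_i)|-\xi_i/2)^+$ is bounded in $L^7$, uniformly in $R$, as one sees by replacing the supremum of the seventh powers by their sum. Both $|\eta_1^R|$ and $|\eta^R_2|$ are at most $\frac32\xi_2+Y^R$, and the two corresponding edges have weights at most $3\xi_2+4Y^R$. Hence
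\begin{equation}\label{etaR}
(\eta^R_1,\eta^R_2)\to(\eta_1,\eta_2)\quad\text{in } L^4,
\end{equation}
and these values are attained at the same two children with probability tending to $1$.

For a subgraph $P$, let $P(v)$ be the set of its edges at $v$.

\begin{proposition}\label{p:local}
Let $P_n$ be a random path or tour such that $w(P_n)=W_n(|P_n|)$ and $|P_n|/n\cvp\delta(\lambda)$. Then $w(P_n)/n\cvp\omega(\lambda)$, and
\[
\frac1n\,\e\sum_{e\in P_n\triangle F^R}(1+w_e^2)=o_{R,n}(1),\qquad
\frac1n\,\e\sum_v\ \sum_{e\in P_n(v)\triangle S^R_v}(1+w_e^2)=o_{R,n}(1).
\]
\end{proposition}

Propositions \ref{p:first} and \ref{p:local} are proved in Sections \ref{sub:rde}--\ref{sub:back}. Their proofs are unchanged if the weights have mean $n-1$ instead of $n$.

\subsection{The central limit theorem}

With a view to Theorem \ref{t:L}, we prove a slightly more general statement.

\begin{proposition}\label{p:clt}
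Let $\psi_n:\{1,\ldots,n\}\to(-\infty,\infty]$ be deterministic and not identically infinite, and let
\[
U:=\min_P\{w(P)+\psi_n(|P|)\}.
\]
Suppose that the minimizer $P_n$ satisfies $|P_n|/n\cvp\delta(\lambda)$. Then $\frac1n\Var U\to\sigma^2(\lambda)\in(0,\infty)$ and $(U-\e U)/\sqrt n\cvd\N(0,\sigma^2(\lambda))$.
\end{proposition}

Theorem \ref{t:W} is the case where $\psi_n$ vanishes at $k_n$ and is infinite elsewhere.

Let $\e_e$ and $\Var_e$ be the expectation and the variance with respect to $w_e$ alone. Let $\Var_v$ be the variance with respect to all the weights at $v$. We identify a set $H$ of edges with the graph that it spans. This graph has $|H|$ edges, $|V(H)|$ vertices and $\kappa(H)$ components. The Hoeffding decomposition of a square-integrable function $f$ of the weights is the orthogonal sum
\[
f-\e f=\sum_{H\ne\emptyset}f_H,\qquad f_H:=\prod_{e\in H}(I-\e_e)\prod_{e\notin H}\e_e\, f .
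\]
With $\|\cdot\|$ the $L^2$ norm, it satisfies
\begin{equation}\label{hoeffding}
\e\Var_ef=\sum_{H\ni e}\|f_H\|^2,\qquad \e\Var_vf=\sum_{H:\,v\in V(H)}\|f_H\|^2 .
\end{equation}
We first examine the decomposition of the local function $\Phi_e$.

\begin{lemma}\label{l:trees}
Fix $R$. For $H\ni e$,
\begin{equation}\label{kernel}
|(\Phi_e)_H|\le C_{R,|H|}\ n^{1-\kappa(H)}\prod_{f\in H}\Big({\bf 1}_{\{w_f\le R\}}+\frac Rn\Big).
\end{equation}
Moreover, $\sum_H|H|\,\|(\Phi_e)_H\|^2\le C_R/n$.
\end{lemma}

\begin{proof}
Let $w'$ be an independent copy of $w$. For $A\subset H$, let $w^A$ be obtained from $w$ by using $w'$ on $A$. Then $(\Phi_e)_H$ is the conditional expectation, given $(w_f)_{f\in H}$, of
\[
\sum_{A\subset H}(-1)^{|A|}\Phi_e(w^A).
\]
This sum is bounded by $2^{|H|}R$. It vanishes unless the following two events occur. The first is that $\min(w_f,w'_f)\le R$ for every $f\in H$. Its conditional probability is at most the product in \eqref{kernel}. The second is that the components of $H$ can be connected by adding at most $R|H|$ edges outside $H$, all of weight at most $R$. It is independent of the first event and of $(w_f)_{f\in H}$. A minimal connecting set with $s$ vertices outside $H$ has $s+\kappa(H)-1$ edges. The second event thus has probability $O(n^{1-\kappa(H)})$, which proves \eqref{kernel}.

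By \eqref{hoeffding}, the sum in the second claim equals $\sum_f\e\Var_f\Phi_e$. The term $f=e$ is $O(1/n)$. Resampling an edge $f\ne e$ changes $\Phi_e$ only if $w_e\le R$ and if $f$ belongs, before or after resampling, to one of the two $R$-balls defining $\theta^R_e$. These balls are independent of $w_e$, and their expected size is bounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:clt}]
The logarithm of an exponential variable $w$ has a log-concave law, which depends on the mean only through a translation. Every log-concave law on the line satisfies a Poincar\'e inequality \cite{bobkov}. Hence, for an absolute constant $C$,
\[
\Var f(w)\le C\,\e[w^2f'(w)^2].
\]
The function $U$ is Lipschitz, and $\partial U/\partial w_e={\bf 1}_{\{e\in P_n\}}$ almost everywhere. Proposition \ref{p:local} applies to $P_n$. Using \eqref{deriv}, and the Efron--Stein inequality for $\Var_v$, we obtain
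\begin{equation}\label{approx}
\frac1n\sum_e\e\Var_e(U-\Phi_e)=o_{R,n}(1),\qquad
\frac1n\sum_v\e\Var_v(U-\Psi_v)=o_{R,n}(1).
\end{equation}
By \eqref{hoeffding}, the first estimate reads
\begin{equation}\label{approx2}
\frac1n\sum_H\sum_{e\in H}\|U_H-(\Phi_e)_H\|^2=o_{R,n}(1).
\end{equation}

\medskip
\emph{Reduction to trees.} By \eqref{kernel}, $\|(\Phi_e)_H\|^2=O(n^{2-2\kappa(H)-|H|})$. There are at most $n^{|V(H)|}$ copies of $H$ in $K_n$. We have $|V(H)|\le|H|+\kappa(H)$, with equality only for forests. So if $H$ is not a tree, its copies contribute $O(1)$ in total to $\sum_H\sum_{e\in H}\|(\Phi_e)_H\|^2$. By the second claim of Lemma \ref{l:trees}, the graphs with more than $J$ edges contribute at most $C_Rn/J$. Let $\mathbb T_J$ be the set of trees in $K_n$ with at least one and at most $J$ edges. With \eqref{approx2}, we get
\begin{equation}\label{nontree}
\frac1n\sum_{H\notin\mathbb T_J}|H|\,\|U_H\|^2\le o_{R,n}(1)+\frac{C_R}{J}+\frac{C_{R,J}}{n}.
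\end{equation}

\medskip
\emph{The variance.} By \eqref{hoeffding},
\[
\sum_v\e\Var_vU-\sum_e\e\Var_eU=\sum_H\big(|V(H)|-|H|\big)\|U_H\|^2 .
\]
The coefficient is $1$ when $H$ is a tree, and differs from $1$ by at most $2|H|$ in general. Letting $n$, then $J$, then $R$ tend to infinity in \eqref{nontree}, we find that
\begin{equation}\label{euler}
\Var U=\sum_v\e\Var_vU-\sum_e\e\Var_eU+o(n).
\end{equation}
We evaluate the two sums. Since $\theta^R_e$ is bounded and independent of $w_e$, we have $n\Var_e\Phi_e=\frac13(\theta^R_e)_+^3+O(1/n)$. Also $\theta^R_e$ converges in law to the sum of two independent copies of $X^R$. By \eqref{approx} and the triangle inequality,
\[
\frac1n\sum_e\e\Var_eU\to\frac16\,\e\big[(X+X')_+^3\big].
\]
Given the weights of the edges not containing $v$, the numbers $X^R(u\to v)$, $u\ne v$, are fixed and bounded. Their empirical distribution converges in probability to the law of $X^R$. Moreover, $|\Psi_v|$ is at most $R$ plus twice the second smallest weight at $v$. Hence $\e\Var_v\Psi_v\to\Var(\min(\lambda,\eta^R_1+\eta^R_2))$. By \eqref{approx} and \eqref{etaR},
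\[
\frac1n\sum_v\e\Var_vU\to\Var\big(\min(\lambda,\eta_1+\eta_2)\big).
\]
Thus $\frac1n\Var U\to\sigma^2(\lambda)<\infty$. Keeping only the graphs with one edge and using \eqref{approx2} again,
\[
\sigma^2(\lambda)\ge\lim_{n\to\infty}\frac1n\sum_e\|U_{\{e\}}\|^2=\frac12\int_0^\infty\big(\e[(X+X'-t)^+]\big)^2\,dt>0 .
\]

\medskip
\emph{Normality.} Let
\[
Z:=\sum_{H\in\mathbb T_J}Z_H,\qquad Z_H:=\frac1{|H|}\sum_{e\in H}(\Phi_e)_H .
\]
By \eqref{approx2} and \eqref{nontree}, $\limsup_n\frac1n\|U-\e U-Z\|^2$ can be made arbitrarily small by choosing $R$ and then $J$ large. Fix $R$ and $J$. The variable $Z_H$ depends only on the weights in $H$. So the joint cumulant of $Z_{H_1},\ldots,Z_{H_r}$ vanishes unless $H:=\bigcup_iH_i$ is connected. In that case it is $O(n^{-|H|})$ by \eqref{kernel}. The number of $r$-tuples whose union is isomorphic to $H$ is $O(n^{|V(H)|})=O(n^{|H|+1})$. Every cumulant of $Z$ is therefore $O(n)$, and the cumulants of $Z/\sqrt n$ of order at least $3$ tend to $0$. Hence every subsequential limit of $Z/\sqrt n$ is a centred Gaussian variable. Together with the convergence of $\frac1n\Var U$, this proves the proposition.
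\end{proof}

\begin{proof}[Proof of Corollary \ref{c:TSP}]
Take $\lambda=\infty$ and $G(x):=\e[(x+X)^+]$. The $\eta_i$ form a Poisson process of intensity $G'(x)\,dx$, which gives the density of $(\eta_1,\eta_2)$. Since $G'(x)=\p(X>-x)=\p(\eta_2>-x)$, the differential equation in \eqref{KM} holds. It implies that $(2+G(x))e^{-G(x)}+(2+G(-x))e^{-G(-x)}$ is constant. The constant is $2$, as one sees when $x\to\infty$, and this gives the condition on $G(0)$. Finally,
\[
\int G(x)G(-x)\,dx=\e\int(x+X)^+(X'-x)^+dx=\tfrac16\,\e[(X+X')_+^3].
\]
So $\sigma_*^2=\sigma^2(\infty)$, and the exponential case follows from Theorem \ref{t:W}.

The weights $u_e:=n(1-e^{-w_e/n})\le w_e$ are uniform on $[0,n]$. Let $P$ be the optimal tour for these weights. With probability $1-O(n^{-20})$, we have $u(P)\le W_n(n)\le Cn$. Remove from $P$ the $m\le Cn^{3/4}$ edges with $u_e>n^{1/4}$. The other edges satisfy $w_e\le(1+n^{-3/4})u_e$. By Lemma \ref{l:join}, the pieces can be joined at a cost $Cm\ln^2(en)\le mn^{1/4}$, which is at most the $u$-weight removed. Hence $0\le W_n(n)-u(P)\le Cn^{1/4}$ with probability $1-O(n^{-20})$. The difference is thus $o(\sqrt n)$ in $L^2$, and the uniform case follows.
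\end{proof}

\section{Proof of Theorem \ref{t:L}}\label{s:L}

Fix $c$ and $\lambda$ as in the theorem, and write $\delta=\delta(\lambda)$. We have $\delta<1$ and $c<\lambda<\infty$. To pass from $W_n(k)$ to $\L(n,c)$ one needs to know how the optimal weight depends on $k$ at the scale $\sqrt n$. It is convenient to soften the constraint on the length, so that the increments in $k$ are bounded. For $k\ge0$, let
\[
U_k:=\min_{P\text{ path}}\big\{w(P)-c|P|+\lambda(k-|P|)^+\big\}.
\]
Clearly $0\le U_{k+1}-U_k\le\lambda$.

If $s_0$ is close to $\delta$, then $c<\Omega'(s_0)<c+\lambda$. The convex function $s\mapsto\Omega(s)-cs+\lambda(s_0-s)^+$ then has its unique minimum at $s_0$. By Proposition \ref{p:first}, if $k/n\to s_0$, the minimizer in $U_k$ has length $(s_0+o(1))n$ in probability, and $\e U_k/n\to\Omega(s_0)-cs_0$. This limit changes sign at $s_0=\delta$. Therefore
\[
\ell_n:=\min\{k:\e U_k\ge0\}\quad\text{satisfies}\quad \ell_n/n\to\delta,\qquad 0\le\e U_{\ell_n}\le\lambda .
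\]
Moreover, Propositions \ref{p:local} and \ref{p:clt} apply to $U_k$ whenever $k/n\to\delta$.

\begin{lemma}\label{l:slope}
If $k/n\to\delta$, then $U_{k+1}-U_k\cvp\lambda-c$.
\end{lemma}

\begin{proof}
The idea is to compare an edge $uv$ with a path $uzv$ through a new vertex $z$.

For an edge $e$, let $U_k^{\rm out}(e)$ be the minimum in $U_k$ restricted to paths avoiding $e$. Let $U_k^{\rm in}(e)$ be the minimum restricted to paths containing $e$, with $w_e$ replaced by $0$. Their difference $\theta_e:=U_k^{\rm out}(e)-U_k^{\rm in}(e)$ is independent of $w_e$, and the minimizer $P_n$ contains $e$ exactly when $w_e<\theta_e$. So $e\in P_n\triangle F^R$ when $w_e$ lies between $\theta_e$ and $\theta^R_e\le R$. The first estimate of Proposition \ref{p:local} now shows that, for a uniformly chosen edge $e$,
\begin{equation}\label{threshold}
\e\big[\min\big(1,|(\theta_e)^+-(\theta^R_e)^+|\big)\big]=o_{R,n}(1).
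\end{equation}
Also $U^{\rm out}_k(e)=U_k$ unless $e\in P_n$, an event of probability $O(1/n)$.

Let $K_n^+$ be obtained from $K_n$ by adding a vertex $z$, with independent weights of mean $n$. Consider the minimization problem with parameter $k+1$ on $K_n^+$. Let $u,v$ be the two nearest neighbours of $z$. The edge $e=uv$ is uniform and independent of the weights of $K_n$. The minimum over paths avoiding $z$ is $U_{k+1}$. The minimum over paths containing $uz$ and $zv$ is
\[
M:=w_{uz}+w_{vz}-c+U^{\rm in}_k(e).
\]
Put $y_u:=w_{uz}-X^R(u\to z)$, and similarly for the other vertices of $K_n$. Let $A$ be the event that $y_u$ and $y_v$ are the two smallest of these numbers and that $\theta^R_e\ge1$. With probability tending to $1$, $u$ and $v$ lie outside each other's $R$-balls in $K_n$, and then $\theta^R_e=X^R(u\to z)+X^R(v\to z)$. Fix $\varepsilon\in(0,1)$. By \eqref{threshold}, outside an event of probability $o_{R,n}(1)$,
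\begin{equation}\label{M}
|M-(U_k+y_u+y_v-c)|\le\varepsilon\qquad\text{on } A .
\end{equation}
By the second estimate of Proposition \ref{p:local} and symmetry, the minimizer on $K_n^+$ uses exactly the edges $S^R_z$ at $z$, again outside an event of probability $o_{R,n}(1)$. Define
\[
A_-:=A\cap\{\lambda-\varepsilon<y_u+y_v<\lambda\},\qquad A_+:=A\cap\{\lambda<y_u+y_v<\lambda+\varepsilon\}.
\]
Outside the exceptional events, the minimizer passes through $uzv$ on $A_-$, so $M\le U_{k+1}$ there. It avoids $z$ on $A_+$, so $M\ge U_{k+1}$ there. With $D:=U_{k+1}-U_k-(\lambda-c)$, we deduce from \eqref{M} that
\[
\p(A_-,\ D<-2\varepsilon)+\p(A_+,\ D>2\varepsilon)=o_{R,n}(1).
\]
The variable $D$ depends only on the weights of $K_n$. The conditional probabilities of $A_\pm$ given these weights converge in probability to constants, namely the probabilities of the corresponding events on $\T$. These constants are bounded away from $0$ as $R\to\infty$. Indeed, as $X$ is unbounded above, the first two children of the root may both have $X(\T_i)>1$, with $\xi_i-X(\T_i)$ in any prescribed small intervals near $\lambda/2$, while all other children have larger values. It follows that $\p(|D|>2\varepsilon)\to0$.
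\end{proof}

\begin{proof}[Proof of Theorem \ref{t:L}]
Lemma \ref{l:slope} holds for every sequence $k\sim\delta n$, and the increments are bounded. Hence $\e[U_{k+1}-U_k]\to\lambda-c$ uniformly over $|k-\ell_n|\le n^{2/3}$. Fix a real $x$ and let $k:=\ell_n+\lceil x\sqrt n\rceil$. Then
\[
\e U_k=(\lambda-c)x\sqrt n+o(\sqrt n).
\]
If $\L(n,c)\ge k$, then $U_k\le0$. Conversely, suppose that $U_k\le0$, with minimizer $P$. If $|P|\ge k$, then $\L(n,c)\ge k$. If $|P|<k$, then $U_k-U_{k-1}=\lambda$, and this event has vanishing probability by Lemma \ref{l:slope}. By Proposition \ref{p:clt},
\[
\p(\L(n,c)\ge k)=\p(U_k\le0)+o(1)\to\p\big(\N(0,\sigma^2(\lambda))\ge(\lambda-c)x\big).\qedhere
\]
\end{proof}

\section{Proofs of Lemma \ref{l:join} and of Propositions \ref{p:first} and \ref{p:local}}\label{s:aux}

\subsection{Joining paths: Proof of Lemma \ref{l:join}}\label{sub:join}

We use a version of P\'osa's rotations \cite{posa} for several paths. The expansion at all scales is in the spirit of Talagrand's treatment of the assignment problem \cite{talagrand}. The final union bound is of the kind used by Lee and Sudakov \cite{lee_sudakov}.

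Write $w_e=\min(w'_e,w''_e)$ with independent exponential variables of mean $2n$. For a set $S$ of $s$ vertices, let $N(S)$ be the set of vertices outside $S$ joined to $S$ by an edge with $w'_e\le128\ln(en/s)$. Let $\mathcal E$ be the event that $|N(S)|\ge9s$ whenever $1\le s\le n/20$. The probability that this fails for a given $s$ is at most
\[
\binom ns\binom n{9s}e^{-32s\ln(en/s)}\le e^{-22s\ln(en/s)}\le n^{-22}.
\]
So $\p(\mathcal E^c)\le n^{-21}$.

Let $b$ be an endpoint of a path of a family. Let $v$ be a vertex which is neither an endpoint nor adjacent to $b$ in the family. A \emph{move from $b$ with pivot $v$} adds the edge $bv$. If $v$ was not covered, it is the new endpoint. Otherwise we delete an edge $vv'$ of the family, and $v'$ is the new endpoint. Here $v'$ must be on the side of $b$ if $v$ lies on the path of $b$, and may be either neighbour of $v$ otherwise. The result is a family with the same number of paths. Covered vertices remain covered, and endpoints other than $b$ remain endpoints.

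\medskip
\emph{Claim. Let $\P$ be a family of $j$ paths. Let $S_0$ be a set of at least $j/2$ of its endpoints, containing all of them except at most two. On $\mathcal E$, at least $n/20$ vertices can be obtained as the last endpoint of a sequence of moves which starts in $S_0$, in which each move is made from the endpoint just created, and which adds a weight at most $C\ln^2(en/j)$.}

\medskip
For a set $S$, let $S^\pm$ be the set of neighbours of $S$ in $\P$. We construct increasing sets $S_t$ with the following property. Each $b\in S_t$ is reached by at most $t$ moves, and these moves alter the edges only at vertices of $S_t\cup S_t^\pm$. Suppose that $s=|S_t|\le n/20$. At least $9s-2s-2\ge5s$ vertices $v\in N(S_t)$ are neither in $S_t^\pm$ nor endpoints of $\P$. Such a vertex is joined to some $b\in S_t$ by an edge of weight at most $128\ln(en/s)$, and is untouched by the moves leading to $b$. It can thus serve as a pivot. The new endpoint is $v$ or a neighbour of $v$ in $\P$, so it is not in $S_t$, and it arises from at most two pivots. Adding the new endpoints to $S_t$ gives $S_{t+1}$, with $|S_{t+1}|\ge3s$. After $O(\ln(en/j))$ steps the size exceeds $n/20$, and each added edge has weight $O(\ln(en/j))$. This proves the claim, however the choices of $v'$ are made.

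\medskip
Suppose now that $j\ge2$, or that $\P$ is a single spanning path. Apply the claim to all the endpoints of $\P$. We get at least $n/20$ vertices $a$, each an endpoint of a modified family $\P_a$. Apply it again to $\P_a$, as follows. If $j=1$, start from the other endpoint. If $j\ge2$, start from the endpoints which are not on the path of $a$, and whenever the pivot lies on that path, delete the edge on the side away from $a$. Then the moving endpoint is never on the path of $a$.

In both cases we obtain a set of at least $n^2/800$ pairs $ab$, which depends only on $\P$ and $w'$, with the following property. After moves of total weight at most $C\ln^2(en/j)$, adding $ab$ merges two paths if $j\ge2$, and closes a tour if $j=1$. Call these pairs the \emph{boosters} of $\P$. For large $n$, at least $n^2/1000$ of them are not edges of $\P$.

Let $C'n$ be an upper bound for $\sum_{j\le n}C\ln^2(en/j)$. Let $K$ be a large constant, and $B':=B+C'+K$. There are at most $2^n(n^2/2)^r/r!$ families with $r$ edges, and each has weight at most $B'n$ with probability at most $(B')^r/r!$. The expected number of families of weight at most $B'n$ is therefore at most $2^ne^{2n\sqrt{B'}}$. Condition on $w'\in\mathcal E$ and on the weights of $\P$. The probability that no booster of $\P$ has $w''_e\le K$ is at most $e^{-Kn/2000}$. For $K$ large, a union bound shows that, outside an event of probability $n^{-21}+e^{-n}$, every family as above of weight at most $B'n$ has a booster of weight at most $K$.

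Starting from $m$ paths of total weight at most $Bn$, we can now reduce the number of paths one at a time, and close a tour at the end if $s=n$. The weight never exceeds $B'n$. The total cost is at most $\sum_{j\le m}(C\ln^2(en/j)+K)=O(m\ln^2(en/m))$. \qed

\subsection{Solutions of the cavity equation}\label{sub:rde}

For a variable $X$ with $\e[X^+]<\infty$, write $G(x):=\e[(x+X)^+]$. This convex function has right derivative $G'(x)=\p(X>-x)$. The points $\eta_i$ form a Poisson process with intensity $G'(x)\,dx$.

\begin{lemma}\label{l:exist}
For every $\lambda\in(1/e,\infty]$, equation \eqref{RDE} has a solution. Every solution is unbounded above and satisfies $\p(|X|>x)\le Ce^{-x/C}$, where $C$ can be chosen locally uniformly in $\lambda\in(1/e,\infty)$.
\end{lemma}

\begin{proof}
For $M\in(0,\infty]$, consider \eqref{RDE} with its right-hand side truncated to $[-M,M]$. For finite $M$ it has a solution, by the Schauder--Tychonoff theorem. We prove the tail bound for all solutions, uniformly in large $M\le\infty$. Under such a bound, weak convergence of $X$ implies locally uniform convergence of $G$. So any limit point as $M\to\infty$ solves \eqref{RDE}.

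For $-M\le x<M$, we have $\p(X>x)=\p(\eta_2>x,\ \eta_1<\lambda-x)$. Hence
\begin{equation}\label{upper}
\p(X>x)\le(1+G(x))e^{-G(x)},\qquad x\ge-M .
\end{equation}
If $\lambda<\infty$, considering the event that there is exactly one point below $|y|+\lambda$, and that it lies below $y+\lambda$, gives
\begin{equation}\label{lower}
G'(y)\ge G(y+\lambda)\,e^{-G(|y|+\lambda)},\qquad -M<y\le M .
\end{equation}

We first show that $G(0)\le3$. If $G(0)>1$, choose $x_0\in(-M,0)$ with $G(x_0)=1$. With probability $1/e$ there is exactly one point below $x_0$, so $\p(X>x_0)\ge1/e$. Thus $G'\ge1/e$ on $[-x_0,\infty)$. By \eqref{upper},
\[
1=\int_{-x_0}^\infty\p(X>x)\,dx\le e\int_{-x_0}^\infty(1+G)e^{-G}G'\,dx=e\,\big(2+G(-x_0)\big)e^{-G(-x_0)}.
\]
This forces $G(0)\le G(-x_0)<3$. In all cases, $G(x)\le3+x^+$.

Next we find $K$ and $p>0$, not depending on $M$, such that $\p(X>-K)\ge p$. If $\lambda=\infty$, then $\p(X>x)\ge e^{-G(x)}$ for $|x|<M$. This gives the bound, and shows that $X$ is unbounded above when $M=\infty$. Suppose that $\lambda<\infty$. If the essential supremum $s$ of $X$ were less than $M$, then \eqref{lower} would fail at $y=-s$. So $s=M$, and $G>0$ on $(-M,\infty)$.

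Choose $\varepsilon>0$ such that $a:=e^{-\varepsilon}$ satisfies $ea\lambda>1$. Let $K=j\lambda<M$ with $j\ge1$, and suppose that $G(K+\lambda)<\varepsilon$. Then $G'(y)\ge aG(y+\lambda)$ on $[-K,K]$. We use the classical argument for oscillation in delay equations. The ratio $r(y):=G(y+\lambda)/G(y)\ge1$ satisfies
\[
r(y)\ge\exp\Big(a\int_y^{y+\lambda}r\Big)\ge ea\int_y^{y+\lambda}r,\qquad 0\le y\le K-\lambda .
\]
By induction, $r(0)\ge(ea\lambda)^j$. On the other hand, $G(y+\frac\lambda2)\ge\frac{a\lambda}2G(y+\lambda)$ for $y=-\frac\lambda2$ and for $y=0$, so $r(0)\le(2/a\lambda)^2$. This is impossible if $j$ is large. For such $j$ we thus have $G(K+\lambda)\ge\varepsilon$, and \eqref{lower} gives $\p(X>-K)\ge\varepsilon e^{-3-K-\lambda}$.

It follows that $G(x)\ge p(x-K)$. By \eqref{upper}, the upper tail of $X$ decays exponentially, and so does $G(-x)=\e[(X-x)^+]$. Finally, for $x>0$,
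\[
\p(X<-x)\le\p(\eta_2<-x)+\p(\eta_1>x)\le G(-x)+e^{-G(x)}.\qedhere
\]
\end{proof}

\subsection{The optimal subgraph of the infinite tree: Proof of Proposition \ref{p:first} (i)}\label{sub:tree}

Fix $\lambda$ and a solution of \eqref{RDE}. Until uniqueness is proved, $\delta(\lambda)$ and $\omega(\lambda)$ refer to this solution. By Kolmogorov's extension theorem, we can attach to the vertices of $\T$ variables $X_v$ which satisfy \eqref{RDE} almost surely at every vertex. We can do so in such a way that, in each generation, they are i.i.d.\ copies of $X$, independent of the weights above that generation. Set $X(v\to u):=X_v$ if $u$ is the parent of $v$. Define the \emph{messages} in the other direction by the same rule. Thus, for every oriented edge,
\[
X(v\to u)=\min(\eta_2,\lambda-\eta_1),
\]
where the $\eta_i$ are the ordered values of $w_{vy}-X(y\to v)$ over the neighbours $y\ne u$ of $v$.

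A random marking of $\T$ is \emph{involution invariant} \cite{aldous_steele} if
\[
\e\sum_{v\sim o}f(o,v)=\e\sum_{v\sim o}f(v,o)
\]
for every nonnegative function $f$ of the unrooted marked tree and of an oriented edge. A property which holds almost surely at the root then holds almost surely at every vertex. The messages are involution invariant. Indeed, by Mecke's formula, the left-hand side is an integral over two independent copies of $(\T,(X_v))$, joined at their roots by an edge whose weight is integrated against Lebesgue measure.

For a vertex $v$, let $\eta_1<\eta_2<\cdots$ be the ordered values of $w_{vy}-X_y$ over its children $y$. The \emph{successor} of $v$ is the child with value $\eta_2$ if $\eta_1+\eta_2<\lambda$, and the child with value $\eta_1$ otherwise. We say that $v$ is \emph{$\varepsilon$-crowded} if $\eta_1+\eta_2<\lambda$ and $\eta_3-\eta_1<\varepsilon$.

\begin{lemma}\label{l:crowded}
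Almost surely, for every $\varepsilon>0$, the ray of successors starting from any vertex contains an $\varepsilon$-crowded vertex.
\end{lemma}

\begin{proof}
It is enough to fix $\varepsilon$ and start from the root. Distinguishing the two kinds of successor, we see that $X$ has density
\[
\nu(x)=G'(x)\alpha(x)+G'(\lambda-x)\beta(x).
\]
Here $\alpha(x)$ is the probability that there is exactly one point below $x$ and that it lies below $\lambda-x$. The other factor is $\beta(x)=e^{-G(\max(x,\lambda-x))}=\beta(\lambda-x)$. The second term is absent if $\lambda=\infty$.

Let $I$ be the event that the ray contains no $\varepsilon$-crowded vertex. Let $q(x)\,dx=\p(I,\,X_o\in dx)$ and $Q(t):=\int_{-t}^\infty q$. The children whose subtree satisfies $I$ have values of intensity $Q(t)\,dt$. Therefore
\[
q(x)=Q(x)\tilde\alpha(x)+Q(\lambda-x)\beta(x),
\]
where $\tilde\alpha\le\alpha$ includes the requirement that the root is not $\varepsilon$-crowded. Since $G'>0$ everywhere, $\tilde\alpha(x)<\alpha(x)$ for $x<\lambda/2$. Multiply by $G'(x)$ and integrate, substituting $t=\lambda-x$ in the second term:
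\[
\int qG'=\int Q\nu-\int QG'(\alpha-\tilde\alpha).
\]
Both $\int qG'$ and $\int Q\nu$ are equal to $\iint q(x)\nu(t){\bf 1}_{\{x+t>0\}}\,dx\,dt$. Hence $Q=0$ on $(-\infty,\lambda/2)$, that is, $q=0$ almost everywhere on $(-\lambda/2,\infty)$. This finishes the proof if $\lambda=\infty$.

If $\lambda<\infty$, let $\rho\le1$ be the smallest constant such that $q\le\rho\nu$ almost everywhere. Let $p:=\p(X>-\lambda/2)>0$. Then $Q(t)\le\rho\,(G'(t)-p)^+\le\rho(1-p)G'(t)$ for all $t$. The equation for $q$ gives $q\le\rho(1-p)\nu$, so $\rho=0$.
\end{proof}

A set $S$ of edges at a vertex is \emph{admissible} if it has two elements, or if it is empty and $\lambda<\infty$. A \emph{competitor} is a random subgraph $F$ of $\T$, involution invariant jointly with the messages, such that $F(v)$ is admissible for every $v$. Put
\[
\delta_F:=\p(F(o)\ne\emptyset),\qquad \omega_F:=\frac12\,\e\sum_{e\in F(o)}w_e,
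\]
and
\[
F^*:=\{uv: w_{uv}<X(u\to v)+X(v\to u)\}.
\]

\begin{lemma}\label{l:optimal}
The graph $F^*$ is a competitor, with $\delta_{F^*}=\delta(\lambda)$ and $\omega_{F^*}=\omega(\lambda)$. Every competitor $F$ satisfies
\[
\omega_F-\omega(\lambda)\ge\lambda\big(\delta_F-\delta(\lambda)\big),
\]
where the right-hand side is $0$ if $\lambda=\infty$. Equality holds only if $F=F^*$ almost surely.
\end{lemma}

\begin{proof}
Fix a vertex $v$. For an edge $e=uv$, let $\eta_e:=w_e-X(u\to v)$. For an admissible set $S$ at $v$, let $h(S):=\sum_{e\in S}\eta_e$, with $h(\emptyset):=\lambda$. These numbers are almost surely distinct. The recursion says that
\[
w_e-X(u\to v)-X(v\to u)=\min_{S\ni e}h(S)-\min_{S\not\ni e}h(S).
\]
Hence $S^*:=F^*(v)$ is the minimizer of $h$. So $F^*$ is a competitor with $\delta_{F^*}=\delta(\lambda)$, and
\[
\omega_{F^*}=\frac12\int_0^\infty t\,\p(X+X'>t)\,dt=\omega(\lambda).
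\]
Define the \emph{gap} $g_e:=|w_e-X(u\to v)-X(v\to u)|>0$. It is the same from both ends of $e$, and it equals the minimum of $h(S)-h(S^*)$ over the sets $S$ with $e\in S\triangle S^*$. Let
\[
r_v(S):=h(S)-h(S^*)-\frac12\sum_{e\in S\triangle S^*}g_e .
\]
If $S\triangle S^*=\{e,f\}$, then $r_v(S)\ge0$, with equality only if $g_e=g_f=h(S)-h(S^*)$. The only other possibility with $S\ne S^*$ is that $S^*=\{e_1,e_2\}$ and $S=\{f_1,f_2\}$ are disjoint, say with $\eta_{e_1}<\eta_{e_2}$. In that case $\eta_{f_i}-\eta_{e_i}\ge\max(g_{e_i},g_{f_i})$ for $i=1,2$. Moreover $\eta_{f_1}-\eta_{e_1}>\eta_{f_1}-\eta_{e_2}\ge g_{f_1}$. So $r_v(S)>0$.

Let $a_v(e):=\frac12(w_e+X(v\to u)-X(u\to v))$. This equals $\eta_e+g_e/2$ if $e\in S^*$ and $\eta_e-g_e/2$ otherwise. Therefore
\begin{equation}\label{reduced}
r_v(S)=\Big(\sum_{e\in S}a_v(e)+\lambda{\bf 1}_{\{S=\emptyset\}}\Big)-\Big(\sum_{e\in S^*}a_v(e)+\lambda{\bf 1}_{\{S^*=\emptyset\}}\Big).
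\end{equation}
Let $F$ be a competitor, with $\omega_F<\infty$ without loss of generality. We have
\[
\e\sum_{ou\in F}|X(u\to o)|\le2\omega_F+\e\sum_i(|X_i|-\xi_i)^+<\infty .
\]
Involution invariance then gives $\e\sum_{e\in F(o)}a_o(e)=\omega_F$. The same holds for $F^*$. By \eqref{reduced},
\[
\omega_F-\omega(\lambda)-\lambda(\delta_F-\delta(\lambda))=\e\big[r_o(F(o))\big]\ge0 .
\]

Suppose that equality holds. Then almost surely $r_v(F(v))=0$ at every vertex. Suppose that $F\triangle F^*$ contains the edge $e$ from a vertex $v$ to its parent. Number the edges from $v$ to its children $e_1,e_2,\ldots$ by increasing value. By the equality case above, $F(v)$ and $F^*(v)$ are, in some order, the best set containing $e$ and the best set avoiding $e$. The former is $\{e,e_1\}$. The latter is $\{e_1,e_2\}$ if $\eta_{e_1}+\eta_{e_2}<\lambda$, and is empty otherwise. So the edge from $v$ to its successor lies in $F\triangle F^*$ and has the same gap as $e$. By iteration, every edge on the ray of successors from $v$ has gap $g_e$.

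By Lemma \ref{l:crowded}, this ray contains a $g_e$-crowded vertex $y$. Number its edges to children as before, so that $e_2$ leads to its successor. The set $F^*(y)$ is not empty. If it contains $e_2$, we can exchange $e_2$ for $e_1$ or $e_3$. If not, it contains $e_1$, which we can exchange for $e_2$. In both cases $h$ increases by less than $g_e$. So $g_{e_2}<g_e$, a contradiction. Thus $F=F^*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:first} (i)]
Take solutions of \eqref{RDE} for parameters $\lambda$ and $\tilde\lambda$. Construct the two systems of messages $(X_v)$ and $(\tilde X_v)$ on the same tree, independently given the weights. The subtrees of the children of the root, with both markings, are i.i.d.\ and independent of $(\xi_i)$. So the two systems are jointly involution invariant. Let $F^*$ and $\tilde F^*$ be the associated subgraphs.

We claim that if $F^*=\tilde F^*$ almost surely, then $X_o=\tilde X_o$ almost surely and $\lambda=\tilde\lambda$. Let $(Y_1,\tilde Y_1)$ and $(Y_2,\tilde Y_2)$ be independent copies of $(X_o,\tilde X_o)$, and let $D_i:=Y_i-\tilde Y_i$. By Mecke's formula, the assumption means that $(Y_1+Y_2)^+=(\tilde Y_1+\tilde Y_2)^+$ almost surely. Thus $D_1+D_2=0$ on $\{Y_1+Y_2>0\}$. Given $\{Y_1>0,Y_2>0\}$, the $D_i$ are i.i.d.\ with sum $0$, so they vanish. Hence $D_2=0$ on $\{Y_2>0\}$. The event $\{Y_2>|Y_1|\}$ has positive probability given $(Y_1,\tilde Y_1)$, so $D_1=0$ almost surely. Then $\min(\eta_2,\lambda-\eta_1)=\min(\eta_2,\tilde\lambda-\eta_1)$ almost surely. Since $\eta_1+\eta_2$ is unbounded above, $\lambda=\tilde\lambda$. This proves the claim.

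Now take $\tilde\lambda=\lambda$. Each of $F^*$ and $\tilde F^*$ is a competitor for the other, so equality holds in Lemma \ref{l:optimal}, and $X_o=\tilde X_o$. This proves uniqueness of the solution. As $X_o$ and $\tilde X_o$ are equal and conditionally independent given $\T$, they are functions of $\T$. The other assertions are in Lemma \ref{l:exist}.
\end{proof}

The claim and Lemma \ref{l:optimal} also show that, for $\lambda<\infty$ and $\tilde\lambda\in(1/e,\infty]\setminus\{\lambda\}$,
\begin{equation}\label{strict}
\omega(\tilde\lambda)-\omega(\lambda)>\lambda\big(\delta(\tilde\lambda)-\delta(\lambda)\big).
\end{equation}
Taking for $F$ the empty graph gives $\omega(\lambda)<\lambda\delta(\lambda)$.

\subsection{Back to the complete graph: Proofs of Propositions \ref{p:local} and \ref{p:first} (ii)}\label{sub:back}

\begin{proof}[Proof of Proposition \ref{p:local}]
Write $\delta=\delta(\lambda)$ and $\omega=\omega(\lambda)$. On the tree $\T$, Mecke's formula and the convergence $X^R\to X$ in $L^8$ give
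\begin{equation}\label{treeapprox}
\e\sum_{e\in F^*(o)\triangle F^R(o)}(1+w_e^2)\to0,\qquad
\e\sum_{e\in F^*(o)\triangle S^R_o}(1+w_e^2)\to0,\qquad R\to\infty .
\end{equation}
For the second limit we have used \eqref{etaR} and the bounds preceding it.

We start with an upper bound on $w(P_n)$. Fix $\varepsilon>0$ and take $R$ large. By \eqref{treeapprox} and local convergence, the subgraph $F^R$ of $K_n$ has the following properties with probability tending to $1$. Its weight is at most $(\omega+\varepsilon)n$. It has at least $(\delta-\varepsilon)n$ vertices of degree $2$. The sum of the degrees of its other vertices is at most $\varepsilon n$. The vertices of degree $2$ therefore induce a union of cycles and of at most $\varepsilon n$ paths. The expected number of cycles of any given length, with all weights at most $R$, is bounded. So there are at most $\varepsilon n$ cycles, with probability tending to $1$. Delete one edge from each cycle, and add single vertices until at least $\min(|P_n|+1,n)$ vertices are covered. This gives a family of at most $4\varepsilon n$ paths. By Lemma \ref{l:join}, with probability tending to $1$,
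\[
w(P_n)/n\le\omega+\varepsilon+C\varepsilon\ln^2(1/\varepsilon).
\]
By \eqref{fourth}, $w(P_n)/n$ is uniformly integrable. Hence $\e[(w(P_n)/n-\omega)^+]\to0$.

Now root $K_n$ at a uniform vertex and mark the edges of $P_n$. Along any subsequence, we can extract a local weak limit $(\T,F)$, which is involution invariant \cite{aldous_steele}. By \eqref{fourth}, the weights of the marked edges at the root are bounded in $L^4$, so none of these edges is lost in the limit. Thus $F$ has all its degrees in $\{0,2\}$, and
\[
\delta_F=\delta,\qquad \omega_F=\lim\e[w(P_n)]/n\le\omega .
\]
The messages are functions of the weighted tree, so $F$ is a competitor. By Lemma \ref{l:optimal}, $F=F^*$ and $\omega_F=\omega$. Together with the upper bound, this shows that $w(P_n)/n\cvp\omega$. It also shows that $(K_n,P_n)$ converges locally to $(\T,F^*)$.

Fix $R$. The edges of $F^R$ have weight at most $R$, and those of $S^R_v$ have weight at most $R$ plus the second smallest weight at $v$. With \eqref{fourth}, this gives uniform integrability. So, as $n\to\infty$, the two quantities in the proposition converge to one half of the first expectation in \eqref{treeapprox} and to the second one, respectively. It remains to let $R\to\infty$.
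\end{proof}

\begin{proof}[Proof of Proposition \ref{p:first} (ii)]
Adding \eqref{strict} to the same inequality with $\lambda$ and $\tilde\lambda$ exchanged shows that $\delta$ is strictly increasing on $(1/e,\infty)$. It is less than $\delta(\infty)=1$ there. By the uniform tail bound of Lemma \ref{l:exist} and by uniqueness, the solution of \eqref{RDE} depends continuously on finite $\lambda$, and so does $\delta(\lambda)$. With $\tilde\lambda=\infty$, \eqref{strict} gives $\lambda(1-\delta(\lambda))\le\omega(\infty)$. So $\delta(\lambda)\to1$ as $\lambda\to\infty$.

For finite $\lambda$, Proposition \ref{p:local} and the inequality $\omega(\lambda)<\lambda\delta(\lambda)$ show that $\L(n,\lambda)\ge\lfloor\delta(\lambda)n\rfloor$ with probability tending to $1$. By the upper bound in \eqref{DG}, $\delta(\lambda)\to0$ as $\lambda\downarrow1/e$. Hence $\delta$ is a homeomorphism onto $(0,1]$.

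Proposition \ref{p:local} now gives $W_n(\lceil sn\rceil)/n\cvp\Omega(s)$ for every $s\in(0,1]$. The function $\Omega$ is continuous on $(0,1]$ by \eqref{equicont}, and at $0$ because $\omega(\lambda)<\lambda\delta(\lambda)$. As $W_n(k)$ is nondecreasing in $k$, the convergence is uniform. Finally, \eqref{strict} says that $\Omega$ has a supporting line of slope $\lambda$ at $\delta(\lambda)$. This slope is a continuous function of the point, so $\Omega'(\delta(\lambda))=\lambda$.
\end{proof}

\end{document}
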